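\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\bS}{\mathbb{S}^1}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\D}{\mathsf{D}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Finite time pinch-off for the Peskin problem\\ with a nearly Hookean tension law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed elastic string immersed in a two-dimensional Stokes fluid can touch itself in finite time. There is no external force, the viscosity is the same on both sides of the string, and the initial curve is smooth, simple and well stretched. The result holds for every smooth increasing tension law that is proportional to $\lambda^{1+\e}$ at small stretch $\lambda$, for any sufficiently small $\e>0$. At the singular time the string is a $C^2$ curve with exactly one double point, and the enclosed fluid has been cut in two. The neck is closed by a hyperbolic flow that the string itself generates over a long range of scales. The proof combines pointwise estimates for this flow, energy estimates that are uniform in the width of the neck, and a shooting argument.
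\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The Peskin problem is the basic model behind the immersed boundary method \cite{Pe72,Pe02}. A closed elastic string
$\Gamma(t)=\{X(s,t):s\in\bS\}$ exerts a force on a viscous incompressible fluid that fills the plane, and it is carried by the resulting flow. If $\cT(\lambda)$ is the tension at stretch $\lambda$, the equations are
\begin{equation}\label{peskin}
\begin{gathered}
-\Delta u+\nabla p=\int_{\bS}\pa_s\bT(X')\,\delta_{X(s,t)}\dd s,\qquad \nabla\cdot u=0,\qquad \pa_tX=u(X,t),\\
\bT(X')=\cT(|X'|)\frac{X'}{|X'|},
\end{gathered}
\end{equation}
with $u$ and $p$ vanishing at infinity. We assume that $\cT\in C^\infty(0,\infty)$ and $\cT,\cT'>0$, which makes the problem parabolic. The Hookean law is $\cT(\lambda)=\lambda$. A configuration is \emph{well stretched} if
\[
|X|_*=\inf_{s\ne s'}\frac{|X(s)-X(s')|}{|s-s'|}>0 .
\]

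For the Hookean law, Lin \& Tong \cite{LT} and Mori, Rodenberg \& Spirn \cite{MRS} proved local well-posedness and the stability of circles. Garc\'ia-Ju\'arez, Mori \& Strain \cite{GMS} reached a critical space and allowed two viscosities. Gancedo, Granero-Belinch\'on \& Scrobogna \cite{GGS} introduced a scalar model for the normal motion and solved it globally for small Lipschitz data. Chen \& Nguyen \cite{CN} then treated the full equation in $\dot B^1_{\infty,\infty}$. For general tension laws, local well-posedness is due to Rodenberg \cite{Ro} and Cameron \& Strain \cite{CS}, and the stability of circles to Garc\'ia-Ju\'arez \& Haziot \cite{GH}; see also \cite{CHN}, and \cite{GHKMZ} for three dimensions. Tong \cite{To} constructed global solutions for a straight string with large tangential deformations. Tong \& Wei \cite{TW} proved global regularity under a condition of medium size on the shape alone.

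These works leave open whether a large smooth solution can break down and, in particular, whether the string can touch itself. We know of no published example of either phenomenon for \eqref{peskin}. Related problems point in both directions. Splash singularities occur when there is a vacuum between the two colliding arcs \cite{CCFGG1,CCFGG2}. A fluid between the arcs tends to prevent them: this is known for two-fluid interfaces \cite{FIL} and for the Muskat problem \cite{GS} under regularity assumptions, and unconditionally for a viscoelastic beam above a wall \cite{GrH}.

In this paper we show that self-contact does occur in \eqref{peskin}, for power laws arbitrarily close to the Hookean one. The fluid is not squeezed out of the neck by pressure. It is pulled out by the tangential motion of the string, which is the part of the dynamics that the model of \cite{GGS} leaves aside.

The paper is organized as follows. Section \ref{sec2} contains the main result and the idea of the proof. In Section \ref{sec3} we describe the initial data and the bootstrap hypotheses. Section \ref{sec4} gives the \emph{a priori} estimates in Sobolev spaces, and Section \ref{sec5} uses them to identify the leading part of the velocity. In Section \ref{sec6} we close the bootstrap by pointwise methods. The theorem is proved in Section \ref{sec7}.

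\subsection{Notation}
We write $\bS=\bR/2\pi\mathbb Z$ and $X'=\pa_sX$, and we identify $\bR^2$ with $\mathbb C$. Given a small $\e>0$, we set
\[
\gamma=1+\e,\qquad \eta=\sqrt\e,\qquad k\ \text{ an odd integer with }\ 6\le \e k\le 6+2\e .
\]
Two more small parameters are chosen later: first $\delta$, depending on $\e$, and then $s_0$, depending on $\e$ and $\delta$. Constants written $C_*$ or $O_*(\cdot)$ are absolute. Constants written $C$, $O(\cdot)$, $\lesssim$ or $\sim$ may depend on $\e$, and on any parameter shown as a subscript, but not on $\delta$, $s_0$, the time or the solution. A quantity is $o(1)$ if it tends to zero with $s_0$, uniformly in everything except $\e$ and $\delta$. We fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$ and $\psi=1$ on $[-\frac12,\frac12]$.

\section{Main result and methodology}\label{sec2}

\subsection{The contour equation}
In terms of the Stokeslet $G$, the system \eqref{peskin} reads
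\begin{equation}\label{contour}
\pa_tX(s)=\int_{\bS}G(X(s)-X(s'))\,\pa_{s'}\bT(X'(s'))\dd s',\qquad
G(z)=\frac1{4\pi}\Big(-\log|z|\,I+\frac{z\otimes z}{|z|^2}\Big).
\end{equation}
We use the local theory of \cite{Ro,CS} in the following form. Every smooth $X_0$ with $|X_0|_*>0$ generates a unique smooth solution. It can be continued as long as $\|X\|_{C^3}+|X|_*^{-1}$ stays bounded. On compact time intervals it depends continuously on $X_0$ in the $C^\infty$ topology. (The passage from low to high norms in these statements is the usual propagation of regularity; the required estimate is the simplest case of Lemma \ref{lem:local} below.)

For the law $\cT(\lambda)=\lambda^{\gamma}$ and a bounded function $\phi$ on $\bS$, we call
\begin{equation}\label{stress}
u_\phi(z)=\frac1{4\pi}\int_{\bS}\phi\,|X'|^{\e}\,\mathrm{Re}\Big[\frac{X'^2}{(X-z)^2}\Big](X-z)\dd s
\end{equation}
the flow generated by the part $\phi$ of the string. It is divergence free. For smooth $\phi$, an integration by parts gives $u_\phi(z)=\int G(z-X)(\phi\bT(X'))'\dd s$; compare \cite{TW}. The choice $\phi=1$ gives $u$.

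\subsection{Main result}

\begin{theorem}\label{teo}
There is $\e_0>0$ with the following property. Let $0<\e\le\e_0$, and suppose that $\cT(\lambda)=K\lambda^{1+\e}$ for $0<\lambda<\lambda_0$, for some $K,\lambda_0>0$. Then there is $X_0\in C^\infty(\bS;\bR^2)$ with $|X_0|_*>0$ whose smooth solution of \eqref{peskin} has a finite lifespan $T$. Moreover:
\begin{enumerate}
\item[(i)] The velocity $\pa_tX$ is bounded. As $t\to T$, $X(\cdot,t)$ converges to a map $X_T$ in $C^N(\bS)$, where $N=\lceil 1/(20\e)\rceil$.
\item[(ii)] $X_T(0)=X_T(\pi)$. The map $X_T$ has no other double point, and it is a smooth immersion on $\bS\setminus\{0,\pi\}$.
\item[(iii)] In coordinates $(x,y)$ centered at the double point, $X_T(\bS)$ is locally the union of two $C^2$ graphs $x=\pm H(y)$, with $0<H(y)\le \mathrm{const}\cdot|y|^{5/2}$ for $y\neq0$.
\end{enumerate}
\end{theorem}

The theorem covers the pure power law $\lambda^{1+\e}$. It also covers laws that are exactly Hookean above an arbitrarily small stretch. It does not cover the Hookean law itself, because $\e>0$ is used in an essential way. The initial curve is found by adjusting finitely many parameters, and we do not claim that the singularity is stable. Although the limit curve is $C^2$, the curvature is unbounded as $t\to T$. Each of the two arcs carries a tiny step, which shrinks to a point and on which $|X'|\to0$.

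If $X$ solves the problem with $\cT(\lambda)=\lambda^\gamma$ and $|X'|$ is bounded, then $\beta X(s,K\beta^\e t)$ solves it with the law of the theorem for small $\beta>0$. So from now on $\cT(\lambda)=\lambda^\gamma$.

\subsection{Methodology}
The string is symmetric about the vertical axis. Near $s=0$ its right half looks like
\begin{equation}\label{model}
(x,y)=\big(d\,e^s,\ s^k/d\big),
\end{equation}
where $2d(t)$ is the distance between $X(0,t)$ and $X(\pi,t)$. This is a short horizontal step from which two almost vertical rays emanate. The tension grows along the rays, so they pull the fluid away from the neck, and $d$ decreases.

Let us explain with a simpler equation why $d$ reaches zero. Put $\xi=\log|y|$ and $\omega=y_s^\gamma/|y|$. Suppose that the rays lie on the axis and that $\omega$ varies slowly with $\xi$. Then, to leading order,
\[
\pa_t\xi=\frac1\pi\int_\xi^\infty\omega\dd\xi',\qquad -\frac{\dot d}{d}=\frac1\pi\int_{-\infty}^\infty\omega\dd\xi' .
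\]
The quantity $R=k/(s\xi_s)$ satisfies $\pa_tR=\Omega$, where $\Omega=ky_s^\e/(\pi|s|)$, and $s\pa_s\Omega\approx(-1+6/R)\Omega$. Hence $P=\int_0^t\Omega\dd t'$ solves
\[
s\pa_sP=-P+6\log\big(1+P/R|_{t=0}\big).
\]
As long as $d>0$, \eqref{model} gives $P\to0$ as $s\to0$, and then this equation bounds $P$ by a constant. But at a fixed label $P$ grows at least linearly in time. So $d$ must vanish in finite time.

The proof makes this rigorous in three steps.
\begin{enumerate}
\item The product $xy$ is almost conserved along trajectories. Since $\e k\approx6$, it follows that the string is almost slack wherever it is not thin. All corrections to the one-dimensional equation then have bounded rates, and they are harmless because the lifespan is short.
\item These corrections lose derivatives. We recover them with an energy estimate that uses only the sign of the Stokes operator, and is therefore uniform in the distance between the rays and their mirror images.
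\item The hyperbolic flow amplifies the terms $s,\dots,s^{k-1}$ in $y$. We remove them with Brouwer's theorem.
\end{enumerate}

The one-dimensional equation is the power-law version of Tong's tangential problem \cite{To}, and its behavior at a slack point resembles the waiting time phenomenon for porous media \cite{ACK}. The idea of isolating the strain produced by all larger scales comes from Kiselev \& \v Sver\'ak \cite{KS}. The idea of making that strain dominant through slow variation across scales comes from Elgindi \cite{El}. The shooting argument is of the kind used in \cite{MZ}.

\section{The initial data and the bootstrap hypotheses}\label{sec3}

\subsection{The initial data}
Let $J(x,y)=(-x,y)$. Our curves satisfy $X(\pi-s)=JX(s)$, and by uniqueness this symmetry is preserved. We describe the right half $|s|\le\pi/2$ and extend scalar quantities to the left half by symmetry.

Fix an even smooth function $\varphi$ with $\varphi(z)=1$ for $|z|\le\frac12$, $\varphi(z)=|z|$ for $|z|\ge2$, and $0\le z\varphi'\le\varphi$. Set
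\[
g(s)=\big(s_0\varphi(s/s_0)\big)^{11k/12},\qquad \ell_0=g(0)^{2/k}=s_0^{11/6},\qquad \varsigma_0=g(0)^{2/(k-1)} .
\]
For $c^0\in\bR^{k-1}$ with $|c^0|\le\delta$, and for $|s|\le1$, define
\begin{equation}\label{data}
X_0(s)=\Big(g(s)e^s,\ \frac1{g(s)}\Big[s^k+\psi(s/\ell_0)\sum_{j=1}^{k-1}c^0_j\,\varsigma_0^{\,k-j}\frac{s^j}{j!}\Big]\Big).
\end{equation}
For $|s|\ge2s_0$ this does not depend on $s_0$ or $c^0$. On $1<\pm s<\pi/2$ we continue $X_0$ by two fixed simple arcs in $\{x>0,\ \pm y>1\}$, ending on the axis, so that the symmetric extension is a smooth immersion. We also set
\[
R_0(s)=\Big(1-\frac{sg'(s)}{kg(s)}\Big)^{-1}\in[1,12].
\]
Then $R_0=1$ for $|s|\le s_0/2$, and $|(s\pa_s)^jR_0|\le C_*$ for $j\le3$.

\subsection{The unknowns}
We measure positions from the point $Z_0(t)=(0,X_2(0,t))$ and write $X-Z_0=(x,y)$. Define
\[
d(t)=x(0,t),\qquad A=-\dot d/d,\qquad \ell=d^{2/k},\qquad \varsigma=d^{2/(k-1)} .
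\]
The local scale of labels, the local length and the local rate of deformation are
\[
L=\max(|s|,\varsigma),\qquad \rho=L|X'|,\qquad \varpi=|X'|^\e/L=\rho^\e L^{-\gamma}.
\]
The \emph{core} is the set $|s|\le3\ell$. There we use
\[
\tilde x=x/d,\qquad \tilde y=d\cdot y,\qquad c_j(t)=\varsigma^{\,j-k}\,\pa_s^j\tilde y(0,t)\quad(1\le j\le k-1).
\]
Note that $c(0)=c^0$. The \emph{rays} are the two intervals $\ell\le|s|\le\frac12$. There we use $w=|s|^{k/2}$ and
\begin{equation}\label{vars}
\begin{gathered}
\xi=\log|y|,\qquad R=\frac{ky}{sy_s},\qquad \omega=\frac{y_s^\gamma}{|y|}=|y|^\e\Big(\frac k{|s|R}\Big)^\gamma,\qquad \mu_j=\frac{\pa_\xi^j\omega}{\omega},\\
\Omega=\frac{\omega R}\pi=\frac{k\,y_s^\e}{\pi|s|},\qquad q=\log\frac{x\,y_s\,R_0}{k\,e^ss^{k-1}},\qquad\text{where }\ \pa_\xi=\frac Rk\,s\pa_s .
\end{gathered}
\end{equation}
A star, as in $\omega^*$, denotes the value on the other ray at the same $\xi$. Time derivatives are taken at fixed $s$. A label is \emph{active} if $2\ell\le|s|\le\frac14$. For an active label, $t_s\ge0$ is the first time at which it is active, and
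\[
P(s,t)=\int_{t_s}^t\Omega(s,t')\dd t' .
\]

\subsection{The hypotheses}
Until the end of Section \ref{sec6}, $X$ is a smooth solution on $[0,t_1]$ with datum \eqref{data}, and the following conditions hold on $[0,t_1]$.
\begin{enumerate}
\item[(H1)] $t_1\le s_0^{1/4}$, $d$ is positive and nonincreasing, and $\|(x,y)-X_0\|_{C^4(\{|s|\ge1/8\})}\le\delta$.
\item[(H2)] In the core, $|\pa_s^j(\tilde x-e^s)|\le\delta L^{k-j}d^{-2}$ for $1\le j\le3$, and $|\pa_s^k\tilde y-k!|\le\delta$.
\item[(H3)] On the rays, $sy>0$ and
\[
|y|\ge\e w,\qquad \tfrac12\le R\le100,\qquad \max_{1\le j\le3}|\mu_j|\le\eta,\qquad \max_{0\le j\le3}|(s\pa_s)^jq|\le1 .
\]
Wherever they are defined, $|\log(\omega/\omega^*)|\le\sqrt\eta$, $|\log(R/R^*)|\le\sqrt\eta$ and $P\le60$.
\item[(H4)] $|c(t)|\le\delta$.
\end{enumerate}

Since $\tilde x(0)=1$ and $\tilde y(0)=0$, Taylor's formula, (H2) and (H4) give, in the core,
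\begin{equation}\label{taylor}
|\tilde x-e^s|\lesssim\delta,\qquad |\pa_s^j(\tilde y-s^k)|\lesssim\delta L^{k-j}\quad(0\le j\le k).
\end{equation}
So for $\ell\le|s|\le3\ell$ the string is a relative $O(\delta)$ perturbation of \eqref{model}. For $\frac18\le|s|\le\frac12$ it is an $O(\delta)$ perturbation of $X_0$. On the rays, both of these reference curves have $y$ odd, $R=R_0$, $q=0$ and $|y|\ge w$. Also, by \eqref{vars},
\begin{equation}\label{mu1}
\mu_1=\e-\gamma\big(R/k+\pa_\xi\log R\big).
\end{equation}
We can therefore take $\delta$ so small that the following holds, with an absolute constant $C_0\ge1$, \emph{at the inactive points of the rays, at the endpoints of the active intervals, and on the whole rays at $t=0$}:
\begin{equation}\label{margin}
\begin{gathered}
|R-R_0|\le\e,\qquad |(s\pa_s)^jq|\le\e,\qquad |\mu_j|\le C_0\e,\qquad |y|\ge w/2,\\
|\log(\omega/\omega^*)|\le\e,\qquad |\log(R/R^*)|\le\e .
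\end{gathered}
\end{equation}
At $t=0$ we also have $\tilde x=e^s$ and $\pa_s^k\tilde y-k!=O(\varsigma_0/\ell_0)=o(1)$ in the core. Thus (H1)--(H4) hold with $t_1=0$.

In what follows $L',\rho',\varpi',w'$ denote values at a second label $s'$.

\begin{lemma}\label{lem:geo}
If $\delta$ is small, the following statements hold.
\begin{enumerate}
\item[(a)] $|L^j\pa_s^jX|\lesssim\rho$ for $1\le j\le3$. In the core, $\rho\sim L^k/d$ and $x\sim d$. If $L\le L'$, then
\[
(L'/L)^{k/100}\lesssim\rho'/\rho\lesssim(L'/L)^{2k}.
\]
In particular $L^{2k}\lesssim\rho\lesssim L^{k/100}$.
\item[(b)] On the rays, $\rho\sim|y|\sim|s|y_s$, $\ \varpi\sim\omega\sim\Omega$, and $x\sim|s|^k/|y|\lesssim w\lesssim\rho$. Moreover $|(s\pa_s)^jy|\lesssim|y|$ for $j\le4$, and $|(s\pa_s)^jx|\lesssim x$ for $j\le3$.
\item[(c)] If $L\le L'$, then $|X(s)-JX(s')|\ge|X(s)-X(s')|\gtrsim\rho'|s-s'|/L'$. If one of the two labels is active, the same lower bound holds for $|y(s)-y(s')|$.
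\item[(d)] On the rays, $\varpi\,(w/\rho)^{1/2}\lesssim|s|^{3/2}$. For $|s|\le6\ell$ we have $\varpi\lesssim\ell^{1/2}L$. For every label, $\int_0^{t_1}\varpi\dd t\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d^2=\varsigma^{k-1}$, the speed of the curve \eqref{model} is comparable to $L^{k-1}/d$. Since $k$ is odd, this curve satisfies (a) and (c) in the core. By (H2) and \eqref{taylor}, so does $X$.

On the rays, \eqref{mu1} and (H3) give
\begin{equation}\label{logR}
|\pa_\xi^j\log R|\le C_*\eta\qquad(1\le j\le3).
\end{equation}
Together with $s\pa_s\log|y|=k/R$, this gives the bounds for $y$, and the bounds for $\rho'/\rho$ along one ray. The bounds for $x$ follow from those for $q$ and from $|y|\ge\e w$. By \eqref{vars} and the bound for $\omega/\omega^*$, points with the same $|y|$ on opposite rays have comparable $|s|$. Hence $\rho(-s)\sim\rho(s)$. The remaining cases of (a) and (c) follow from $y_s\sim\rho/L$ on the rays and from (H1).

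For (d), note that $\e k/2-\gamma\ge3/2$. On the rays,
\[
\varpi(w/\rho)^{1/2}\lesssim\varpi(w/\rho)^\e=|s|^{\e k/2-\gamma}.
\]
For $|s|\le6\ell$ we have $\varpi\sim\ell^{\e k/2-\gamma}(L/\ell)^{\e k-\gamma}$. Finally, $\varpi\lesssim1$ while a label is inactive, and $P\le60$ controls the time during which it is active.
\end{proof}

Cut the string into symmetric \emph{pieces} on which $L$ lies in a dyadic interval. Sums over primed quantities are sums over pieces. By \eqref{stress}, the flow generated by any part of a piece satisfies, at distance $r$ from that part,
\begin{equation}\label{piece}
|\nabla^iu_\phi|\lesssim_i\varpi'\rho'^2\,r^{-1-i}.
\end{equation}
By Lemma \ref{lem:geo}(a), the following sums are geometric:
\begin{equation}\label{sums}
\sum_{L'\lesssim L}\varpi'\rho'\lesssim\varpi\rho\lesssim1,\qquad \sum_{L'\gtrsim L}\varpi'/\rho'\lesssim\varpi/\rho .
\end{equation}

\section{\emph{A priori} estimates in $H^m$}\label{sec4}

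\subsection{Near and far flows}
Fix a time and a label $\bar s$, and evaluate $L,\rho,\varpi$ at $\bar s$. The \emph{window} of $\bar s$ is the interval $|s-\bar s|\le L/4$. It is called \emph{double} if $\bar s$ is active, and \emph{single} otherwise. The near flow $u_n$ is generated by the part $\psi(4(s-\bar s)/L)$ of the string, together with its mirror image if the window is double. The far flow is $u_f=u-u_n$.

Let $|s-\bar s|\le L/16$. By Lemma \ref{lem:geo} and (H1), the part of a piece that contributes to $u_f$ is at distance $\gtrsim\rho+\rho'$ from $X(s)$. So \eqref{piece} and \eqref{sums} give, at $X(s)$,
\begin{equation}\label{far}
|u_f|\lesssim1,\qquad |\nabla u_f|\lesssim\sum_{L'\gtrsim L}\varpi',\qquad |\nabla^iu_f|\lesssim_i\varpi\rho^{1-i}\quad(i\ge2).
\end{equation}

To study $u_n$, we map the window onto $[-1,1]$, translate the curve (only vertically, for a double window) and divide it by $\rho$. We keep the name $X=(x,y)$ for the rescaled curve. It satisfies
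\[
\|X\|_{C^3}\lesssim1,\qquad |X(s)-X(s')|\gtrsim|s-s'| .
\]
For a double window there is also a number $h$, with $L^k\lesssim h\lesssim w/\rho\lesssim1$, such that
\[
y_s\sim1,\qquad x\sim h,\qquad \|x\|_{C^3}\lesssim h .
\]
In these variables $u_n(X)=4^\gamma\varpi\rho\,\cG F$, where
\[
F=(\psi\bT(X'))',\qquad \cG f(s)=\sum_Q\int G(\Delta)\,Qf(s')\dd s',\qquad \Delta=X(s)-QX(s').
\]
Here $Q=I$ for a single window and $Q\in\{I,J\}$ for a double one. Put $\sigma=s-s'$, $h_I=0$ and $h_J=h$. Then $|\Delta|\sim|\sigma|+h_Q$. Let $\D=\pa_s+\pa_{s'}$, and let $\cG_i$ be the operator obtained by replacing $G(\Delta)$ with $\D^i[G(\Delta)]$. Differentiating at fixed $\sigma$ gives
\begin{equation}\label{leibniz}
\pa_s^m\cG F=\sum_{i=0}^m\binom mi\cG_iF^{(m-i)} .
\end{equation}
Since $|\D^i\Delta|\lesssim|\Delta|$ for $i\le2$, the kernels of $\cG_1$ and $\cG_2$ are bounded. In particular $\|\cG F\|_{C^1}\lesssim1$.

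Fix an even function $\chi\in C_c^\infty(-\frac14,\frac14)$, nonincreasing in $|s|$ and equal to $1$ on $[-\frac18,\frac18]$. The matrix $\bA=\nabla\bT(X')$ is symmetric and comparable to $|X'|^\e I$.

\begin{lemma}\label{lem:local}
Let $m\ge10$, $Z=\pa_s^mX$ and $\mathcal N=1+\|X\|_{H^m(-1,1)}$. There is $\beta=\beta(m)>0$ such that, uniformly in $h$,
\[
\int\chi^2\bA Z\cdot\pa_s^m\cG F\dd s\le C_m\|\chi Z\|_{L^2}^2+C_m\mathcal N^{2-\beta}.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $m$. Call a function \emph{negligible} if its $L^2$ norm on $\operatorname{supp}\chi$ is $O(\mathcal N^{1-\beta})$ for some $\beta>0$. Let $S=\pa_s^{m-1}(\psi\bT(X'))$. By the chain rule and the Gagliardo--Nirenberg inequalities, $\|S\|_{L^2}\lesssim\mathcal N$. On $\operatorname{supp}\chi$ we have $S=\bA Z+S_1$, where $S_1$ and $S_1'-(m-1)\bA'Z$ are negligible.

\subsubsection*{A class of kernels}
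Call an operator \emph{admissible} if it is a sum of operators with kernels
\[
\mathsf k(s,s')=\mathsf c(s)\frac{\sigma}{\sigma^2+h_Q^2}+O\Big(1+\frac{h_Q}{\sigma^2+h_Q^2}\Big),\qquad |\mathsf c|\lesssim1,\quad |\pa_{s'}\mathsf k|\lesssim\sigma^{-2}.
\]
The first term is a conjugate Poisson kernel or the Hilbert kernel, and the second is integrable. So an admissible operator is bounded on $L^2$, and it maps compactly supported Lipschitz functions to bounded functions, uniformly in $h$.

The kernels $\nabla G(\Delta)$, $\pa_{s'}[G(\Delta)]$ and $\pa_{s'}\D[G(\Delta)]$ have this form. Indeed, $\nabla G$ is odd and homogeneous of degree $-1$. For $Q=I$ we insert $\Delta=X'(s)\sigma+O(\sigma^2)$ and $\D\Delta=X''(s)\sigma+O(\sigma^2)$. For $Q=J$ the second components have the same expansions, while the first components are $O(h)$ and contribute $O(h/(\sigma^2+h^2))$. Consequently $\cG\pa_s$, $\cG_1\pa_s$ and $\cG_2$ are admissible.

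Next, an operator with a \emph{bounded} kernel such that $|\pa_{s'}\mathsf k|\lesssim\sigma^{-2}$ maps $S$ to a negligible function. To see this, cut the kernel smoothly at $|\sigma|=\nu$ and integrate by parts in the outer part. This gives the bound $C\nu\mathcal N+C\nu^{-2}(1+\|X\|_{H^{m-1}})$, and we interpolate and optimize in $\nu$. The same holds for $Z$ if the kernel vanishes near $s'=\pm1$. The commutator of $\chi$ with an admissible operator has such a bounded kernel. Hence, for an admissible operator $\mathcal K$,
\begin{equation}\label{adm}
\|\chi\,\mathcal KS\|_{L^2}\lesssim\|\chi Z\|_{L^2}+\mathcal N^{1-\beta},
\end{equation}
and the same bound holds for $\mathcal KZ$ if the kernel vanishes near $s'=\pm1$.

\subsubsection*{Bound of the terms with $i\le2$}
In \eqref{leibniz} these terms add up to
\[
\mathcal PS+(m-1)\cG_1S'+\binom m2\cG_2S,\qquad \mathcal P=\pa_s\cG\pa_s .
\]
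The last two are covered by \eqref{adm}. For the first we write
\[
\langle\chi^2\bA Z,\mathcal PS\rangle=\langle\chi^2S,\mathcal PS\rangle+\langle(\chi^2S_1)',\cG S'\rangle ,
\]
and the second term is again covered by \eqref{adm}. The operator $\mathcal P$ is symmetric. Off the diagonal its kernel $\mathsf p$ satisfies $|\mathsf p|+|\sigma\pa_{s'}\mathsf p|\lesssim\sigma^{-2}$. The standard localization formula gives
\[
\langle\chi^2S,\mathcal PS\rangle=-\langle(\chi S)',\cG(\chi S)'\rangle+\frac12\iint(\chi(s)-\chi(s'))^2\,S(s)\cdot\mathsf p(s,s')S(s')\dd s\dd s' .
\]
The double integral has a bounded kernel, so it is $O(\mathcal N^{2-\beta})$. The first term is nonpositive. Indeed, the force $(\chi S)'$ has mean zero, and $\langle(\chi S)',\cG(\chi S)'\rangle$ is the Dirichlet integral of the Stokes flow it generates. For a double window, it is half the Dirichlet integral of the flow generated by this force and its mirror image.

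\subsubsection*{Bound of the terms with $i\ge3$}
These are sums of integrals
\[
\int\nabla^rG(\Delta)[\D^{i_1}\Delta,\dots,\D^{i_r}\Delta]\,QF^{(i_0)}(s')\dd s',\qquad i_0+\dots+i_r=m,\quad i_0\le m-3,
\]
with $i_1,\dots,i_r\ge1$. If $r=1$ and $i_1=m$, then $\D^m\Delta=Z(s)-QZ(s')$. The integral is then a bounded matrix times $Z$ plus an admissible operator applied to $Z$, and \eqref{adm} applies.

We claim that all the other integrals are negligible. Each component of $\D^i\Delta$ is either a \emph{difference} $f^{(i)}(s)-f^{(i)}(s-\sigma)$ with $f\in\{x,y\}$, or the \emph{sum} $x^{(i)}(s)+x^{(i)}(s-\sigma)$. Sums occur only for $Q=J$. Fix $\sigma$ and interpolate between $C^3$ and $H^m$. In $L^{2/\theta}(\mathrm ds)$ we obtain the following bounds:
\[
\begin{array}{lll}
F^{(i_0)}: & C\mathcal N^\theta, & \theta=(i_0-1)_+/(m-3),\\
\text{a difference of order } i: & C|\sigma|\,\mathcal N^\theta, & \theta=(i-2)_+/(m-3),\\
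\text{a sum of order } i: & Ch^{1-\theta}\mathcal N^\theta,\quad & \theta=(i-3)_+/(m-3).
\end{array}
\]
The exponents add up to some $\Theta\le1$. Equality holds in only two cases: $r=1$ and the factor is a difference; or $r=2$, $i_0=0$ and one factor is a difference of order $m-1$.

We apply H\"older's inequality in $s$ and Minkowski's inequality in $\sigma$, using $|\nabla^rG(\Delta)|\lesssim(|\sigma|+h_Q)^{-r}$. Suppose first that $\Theta<1$. If there are no sums, we get $C\mathcal N^\Theta$. If there is at least one sum, we get
\[
C\mathcal N^\Theta h^{-\Theta}\int_{-2}^2\frac h{|\sigma|+h}\dd\sigma\lesssim\mathcal N^\Theta .
\]
If $\Theta=1$, there is a difference of order $3\le i\le m-1$, and any sum has $\theta=0$. Interpolating with the trivial bound for this difference, we can estimate it instead by $C|\sigma|^{1/2}\mathcal N^{\theta}$ in $L^{2/\theta}$, with $\theta=(i-\frac52)/(m-3)$. This makes $\Theta<1$, at the cost of the integrable factor $|\sigma|^{-1/2}$. The claim follows.
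\end{proof}

\subsection{The energy estimate}
We return to the original variables.

\begin{prop}\label{prop:high}
For every $j\ge1$ and $\nu>0$ we have $|L^j\pa_s^jX|\le C_{j,\nu}\,\rho L^{-\nu}$. On double windows we also have $|L^j\pa_s^jx|\le C_{j,\nu}\,xL^{-\nu}$.
\end{prop}

\begin{proof}
With $L=L(\bar s,t)$, set
\[
E(\bar s,t)=L^{2m-1}\int\chi^2\Big(\frac{4(s-\bar s)}L\Big)\bA\pa_s^mX\cdot\pa_s^mX\dd s,\qquad
\cA(\bar s,t)=\int_{-\pi/2}^{\pi/2}\frac{\varpi(s',t)}{L+|s'|}\dd s' .
\]
Since $L$ is nonincreasing in time, so is the weight $L^{2m-1}\chi^2$. By \eqref{far} and the bound for $\|\cG F\|_{C^1}$, we have $|\nabla u_f|\lesssim\cA$ and $|\pa_t\bA|\lesssim\cA|\bA|$. The constants here do not depend on $m$. All the terms of $\pa_s^m[u_f(X)]$ other than $\nabla u_f\,\pa_s^mX$ contain a factor $\nabla^iu_f$ with $i\ge2$. By \eqref{far}, after rescaling they equal $\varpi\rho$ times a negligible function.

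We apply Lemma \ref{lem:local} and Young's inequality, and we bound $\mathcal N^2$ using the energies of finitely many labels in the window. For every $\kappa>0$ this gives
\begin{equation}\label{energy}
\pa_tE\le(C\cA+C_m\varpi)E+\varpi\Big(\kappa\sup_{|s'-\bar s|\le L/4}E(s',t)+C_{m,\kappa}\Big),
\end{equation}
with $C$ independent of $m$.

Let $W=\exp(C\int_0^t\cA\dd t')$. Lemma \ref{lem:geo}(d) gives $1\le W\lesssim L^{-C}$. If $|s'-\bar s|\le L(\bar s,t)/4$, the same lemma gives
\[
\int_0^t|\cA(s',t')-\cA(\bar s,t')|\dd t'\lesssim\int_\bR\frac{L}{(L+|s|)^2}\dd s\lesssim1 ,
\]
so $W(s',t)\lesssim W(\bar s,t)$. Let $M=\sup_{\bar s,t}E/W$, which is finite because the solution is smooth. By \eqref{data}, $E(\cdot,0)\le C_m$. Gronwall's inequality in \eqref{energy}, with $\int\varpi\dd t\lesssim1$, yields
\[
M\le C_m(1+\kappa M+C_{m,\kappa}).
\]
Taking $\kappa$ small, we get $E\le C_mL^{-C}$.

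Since $\rho\gtrsim L^{2k}$ and $h\gtrsim L^k$, the rescaled functions $X$ and $x/h$ are bounded in $H^m(-1,1)$ by $C_mL^{-C}$, still with $C$ independent of $m$. They are also bounded in $C^3$. The proposition follows by interpolation, with $m$ large.
\end{proof}

\section{Estimates for the velocity}\label{sec5}

By Proposition \ref{prop:high}, any fixed polynomial in the $C^{k+2}$ norms of the rescaled functions $X$ and $x/h$ is $O(L^{-1/4})$. In particular \eqref{leibniz} gives, at the center of a window,
\begin{equation}\label{near}
|L^j\pa_s^j[u_n(X)]|\lesssim\varpi\rho\,L^{-1/4}\qquad(0\le j\le k),
\end{equation}
and the factor $L^{-1/4}$ can be omitted for $j\le1$. Together with \eqref{far}, this shows that
\begin{equation}\label{outer}
|\pa_tX|\lesssim1\ \text{ on }\bS,\qquad \|\pa_t(x,y)\|_{C^4(\{|s|\ge1/8\})}\lesssim1 .
\end{equation}

Let $v$ be the vertical component of $u$, as a function of the position measured from $Z_0$. It is even in the horizontal variable. To \emph{flatten} a part of the rays means to replace $x$ by $0$ in \eqref{stress}. The flattened rays and their mirror images produce on the axis the vertical velocity
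\[
V(y)=\frac1{2\pi}\,\pv\int_{\rm rays}\frac{y_s(s')^\gamma}{y(s')-y}\,y_s(s')\dd s' .
\]
On a piece of the rays we have $x\lesssim w'$ and $|x_s|\lesssim(w'/\rho')y_s$. By the mean value theorem, at points whose vertical distance from the piece is $\gtrsim\rho'$, flattening changes the flow and its derivatives by at most $Cw'/\rho'$ times the bound \eqref{piece}. By Lemma \ref{lem:geo}(d),
\begin{equation}\label{flat}
\sum_{\rm rays}\varpi'\,w'/\rho'\lesssim1 .
\end{equation}

\subsection{The velocity in the core}

\begin{lemma}\label{lem:core}
In the core, for $1\le j\le k$,
\[
|\pa_t\pa_s^j\tilde x|\lesssim L^{k-j}d^{-2},\qquad |\pa_t\pa_s^j\tilde y|\lesssim L^{k-j}.
\]
Moreover, with the integral taken over both rays,
\begin{equation}\label{A}
A=\frac1{2\pi}\int_{\rm rays}\omega\dd\xi+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_o$ be the flow generated by the labels $|s'|\ge6\ell$ and their mirror images. By symmetry and incompressibility, its horizontal component vanishes at $Z_0$, and $\nabla u_o(Z_0)=\operatorname{diag}(-A_o,A_o)$ for some number $A_o$. Flattening and \eqref{flat} show that $A_o$ equals the right side of \eqref{A}.

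The pieces that generate $u_o$ are at vertical distance $\gtrsim\rho'$ from the core, and the core lies within distance $O(d)$ of $Z_0$. Let $\hat u_o$ be $u_o$ minus its affine Taylor polynomial at $Z_0$. By \eqref{piece}, \eqref{sums} and Lemma \ref{lem:geo}(d), $|\nabla^i\hat u_o|\lesssim\ell^{3/2}d^{1-i}$ in the core for $0\le i\le k$.

The remaining pieces satisfy $\sum\varpi'\lesssim\ell^{3/2}$ and $\sum\varpi'\rho'\lesssim\ell^{3/2}d$. We estimate their flow by \eqref{near} and \eqref{piece}. At $s=0$ this gives $\dot d=-A_od+O(\ell^{3/2}d)$. Hence $A=A_o+O(\ell^{3/2})$, which proves \eqref{A}. For $1\le j\le k$ it gives
\[
|\pa_s^j(\pa_tx+Ax)|+|\pa_s^j(\pa_ty-Ay)|\lesssim\ell^{3/2}L^{-1/4}\rho L^{-j}\lesssim L^{k-j}/d ,
\]
where we used $L\ge\varsigma\ge\ell^2$. It remains to note that $\pa_t\tilde x=(\pa_tx+Ax)/d$ and $\pa_t\tilde y=d\,(\pa_ty-Ay)$.
\end{proof}

\subsection{The velocity on the rays}

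\begin{lemma}\label{lem:ray}
Let $a=\pa_t\xi$ and $a^\circ=(V(y)-V(0))/y$. At active labels,
\[
|\pa_\xi^j(a-a^\circ)|\lesssim1\quad(0\le j\le4),\qquad |\pa_t(s\pa_s)^jq|\lesssim1\quad(0\le j\le3).
\]
\end{lemma}

\begin{proof}
Fix an active label $\bar s$, and write $\|f\|=\max_{j\le4}|(s\pa_s)^jf(\bar s)|$. For $0\le\vartheta\le1$ we compare $v(\vartheta x,y)$ with $V(y)$. We split both into a near part, an outer part and an inner part, with subscripts $n$, $o$ and $i$. The outer part consists of the labels $|s'|\ge\frac12$ and of the points of the rays with $|y(s')|\ge C|y(\bar s)|$, where $C$ is so large that these points lie outside the window. The inner part is the rest of the far flow. Labels outside the rays do not contribute to $V$.

\subsubsection*{Bound of the near part}
In the rescaled window, the argument of the Stokeslet is now
\[
\Delta=(\Delta_1,\Delta_2)=\big(\vartheta x(s)\mp x(s'),\ y(s)-y(s')\big).
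\]
Up to the loss $L^{-\nu}$ of Proposition \ref{prop:high}, we have $|\D^j\Delta_1|\lesssim\min(h,|\Delta|)$ and $|\D^j\Delta_2|\lesssim|\sigma|$. For the upper sign this uses $|\Delta|\gtrsim|\sigma|+(1-\vartheta)h$. Hence
\[
\big|\D^j[G(\Delta)-G(0,\Delta_2)]\big|\lesssim L^{-j\nu}\log(1+h/|\sigma|).
\]
The integral of the logarithm is $O(h^{1/2})$. Flattening changes $F$ by $O(hL^{-C\nu})$ in $C^4$. So \eqref{leibniz} gives
\[
\|v_n(\vartheta x,y)-V_n(y)\|\lesssim\varpi\rho\,(w/\rho)^{1/2}L^{-1/4}\lesssim L\rho .
\]

\subsubsection*{Bound of the inner part}
These pieces are at vertical distance $\gtrsim\rho$ from $X(\bar s)$, and they have $\rho'\lesssim\rho$ and $w'\lesssim w$. Flattening a piece of the rays, and moving the point $(\vartheta x,y)$ to the axis, makes a relative error $O(w'/\rho'+w/\rho)=O(w/\rho')$. The pieces with $|s'|\le\ell$ are dropped, which is also a relative error $O(w/\rho')$, since $\rho'\lesssim d\le w$ for them. By \eqref{piece} and \eqref{sums},
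\[
\|v_i(\vartheta x,y)-V_i(y)\|\lesssim L^{-1/4}\sum\frac{\varpi'\rho'^2}{\rho}\,\frac w{\rho'}\lesssim L^{-1/4}\varpi w\lesssim L\rho .
\]
At the point $(d,0)$, the same argument with \eqref{flat}, and with \eqref{near} for the window of $s=0$, gives
\[
|(v_n+v_i)(d,0)-(V_n+V_i)(0)|\lesssim\sum\varpi'w'+\ell^{3/2}d\lesssim\rho .
\]

\subsubsection*{Bound of the outer part}
Since $v_o$ is even in the horizontal variable,
\[
\|v_o(\vartheta x,y)-v_o(0,y)\|+|v_o(d,0)-v_o(0,0)|\lesssim L^{-1/4}w^2\sum\varpi'/\rho'\lesssim L^{-1/4}\varpi w\lesssim L\rho .
\]
By \eqref{flat}, the function $e=v_o(0,\cdot)-V_o$ satisfies $|e^{(j)}|\lesssim\rho^{1-j}$ for $1\le j\le4$ on the segment between $0$ and $y(\bar s)$. Hence $\|e(y)-e(0)\|\lesssim\rho$, by Lemma \ref{lem:geo}(b).

\subsubsection*{Conclusion}
Adding these bounds, we find
\[
\|v(x,y)-v(d,0)-V(y)+V(0)\|\lesssim\rho,\qquad \|v(x,y)-v(\vartheta x,y)\|\lesssim L\rho .
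\]
Since $\pa_ty=v(x,y)-v(d,0)$, the first bound and \eqref{logR} give the estimate for $a-a^\circ$. The flow is incompressible and does not cross the axis, so
\[
\pa_t(x\,y_s)=\pa_s\Big[x\int_0^1\big(v(x,y)-v(\vartheta x,y)\big)\dd\vartheta\Big].
\]
The second bound and Proposition \ref{prop:high} now give the estimate for $q$.
\end{proof}

\section{Pointwise estimates on the rays}\label{sec6}

\begin{prop}\label{prop:boot}
Let $\e$, then $\delta$, then $s_0$ be small enough. If {\rm(H1)--(H4)} hold on $[0,t_1]$, then all the inequalities in {\rm(H1)--(H3)} are strict, and $A\gtrsim s_0^{-1/2}$ on $[0,t_1]$.
\end{prop}

The rest of this section is the proof. Unless stated otherwise, labels are active. An error $O(1)$ in a time derivative contributes only $o(1)$, because $t_1\le s_0^{1/4}$. Also, (H3) gives
\begin{equation}\label{intomega}
\int_{t_s}^t\omega\dd t'\le2\pi P\le C_* .
\end{equation}

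\subsection{The nonlocal operator}
In the variable $\xi$,
\[
2\pi a^\circ(\xi)=\pv\int\frac{\omega(\xi+z)}{1-e^{-z}}\dd z+\int\frac{\omega^*(\xi+z)}{1+e^{-z}}\dd z .
\]
Here and below, each integral extends over the corresponding ray. The ends of the rays are at distance at least $1$ from $\xi$, and $\omega\lesssim1$ there. By (H3), $\omega(\xi+z)/\omega(\xi)$ lies between $e^{-\eta|z|}$ and $e^{\eta|z|}$. The first kernel is positive for $z>0$ and decays exponentially as $z\to-\infty$. The difference of the two kernels is $1/\sinh z$. So Lemma \ref{lem:ray} gives
\begin{equation}\label{abound}
a\ge-C_*\omega-C,\qquad |a-a^*|\le C_*\omega+C ,
\end{equation}
the second bound when both points are active.

Let $b=\pa_\xi a$, and introduce the kernels
\[
K_+(z)=\frac1{4\sinh^2(z/2)},\qquad K_-(z)=\frac1{4\cosh^2(z/2)},\qquad K_1(z)=\frac{\operatorname{sgn}z}{e^{|z|}-1}.
\]
They satisfy
\[
\frac1{1-e^{-z}}=\mathbf 1_{z>0}+K_1,\qquad K_1'=-K_+,\qquad |K_1|\le\min(1,|z|)K_+,\qquad \int_\bR K_-=1 .
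\]
We differentiate $a^\circ$ and integrate by parts. All terms coming from the ends of the rays are $O(1)$. For $0\le j\le3$ and $f=\pa_\xi^j\omega$ we obtain
\begin{equation}\label{bj}
\begin{gathered}
-2\pi\,\pa_\xi^jb=\mathcal Lf+f+\int K_-(z)f^*(\xi+z)\dd z+O(1),\\
\mathcal Lf:=\pv\int K_+(z)\big(f(\xi)-f(\xi+z)\big)\dd z=-\pv\int K_1(z)\,\pa_\xi f(\xi+z)\dd z+O(1).
\end{gathered}
\end{equation}
Since $|\mu_j|\le\eta$ for $1\le j\le3$, the cases $j=0$ and $j=1$ give
\begin{equation}\label{b}
b=-\frac{\omega+\omega^*}{2\pi}+O_*(\eta\omega)+O(1),\qquad \pa_\xi b=O_*(\eta\omega)+O(1).
\end{equation}
In particular, for small $\e$,
\begin{equation}\label{b2}
0.9\,\omega/\pi-C\le-b\le1.1\,\omega/\pi+C .
\end{equation}
Finally, the definitions \eqref{vars} give the exact identities
\begin{equation}\label{evol}
\pa_tR=-bR,\qquad \pa_t\omega=(\e a+\gamma b)\omega,\qquad \pa_t\pa_\xi=\pa_\xi\pa_t-b\,\pa_\xi .
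\end{equation}

\subsection{Closing the bootstrap}

\subsubsection*{Bound of $\mu_j$}
With $\mu_0=1$ and $b^{(i)}=\pa_\xi^ib$, the identities \eqref{evol} give
\[
\pa_t\mu_j=\sum_{i=1}^j\binom ji\Big[\mu_{j-i}\big(\e b^{(i-1)}+\gamma b^{(i)}\big)-\mu_{j-i+1}b^{(i-1)}\Big].
\]
Fix $j\in\{1,2,3\}$ and write $\mu=\mu_j$. By \eqref{b} and $\eta^2=\e$,
\[
\pa_t\mu=\gamma b^{(j)}+\zeta\,b^{(j-1)}+O_*\big(\omega(\e+|\mu|)\big)+O(1),
\]
where $|\zeta|\le C_*\eta$, and $\zeta=0$ if $j=1$. We insert \eqref{bj}, using the first form of $\mathcal L$ for $b^{(j)}$ and the second form for $b^{(j-1)}$. The result is
\begin{multline}\label{mueq}
\pa_t\mu+\pv\int\mathsf K(z)\big(\mu(\xi)-\mu(\xi+z)\big)\dd z\\
=O_*\Big(\omega\Big[\e+|\mu|+\int K_-(z)e^{\eta|z|}|\mu^*(\xi+z)|\dd z\Big]\Big)+O(1),
\end{multline}
where $\mathsf K=\frac1{2\pi}(\gamma K_++\zeta K_1)\,\omega(\xi+z)$. This kernel is positive. Thus the term of Hilbert type is absorbed by the dissipation, as in \cite[Lemma 3.1]{GGS}.

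Let $\Psi=2C_0\e(2R)^M$, where $M$ is an absolute constant to be chosen. We claim that $|\mu|<\Psi+C_1t$ on both rays, for a suitable $C_1=O(1)$. We take $s_0$ so small that $C_1t_1\le\e$. By \eqref{margin}, a first point of equality has $t>0$ and is active. Suppose that $\mu>0$ there; the other sign is treated in the same way.

If $M\sqrt\eta$ is small, then \eqref{logR} and (H3) give $|\pa_\xi\log\Psi|\le\frac14$, $|\pa_\xi^2\log\Psi|\le\frac14$ and $\Psi^*\le2\Psi$. At the point of equality, therefore,
\[
\pv\int\mathsf K\big(\mu(\xi)-\mu(\xi+z)\big)\dd z\ge\pv\int\mathsf K\big(\Psi(\xi)-\Psi(\xi+z)\big)\dd z\ge-C_*\omega\Psi .
\]
So \eqref{mueq} gives $\pa_t\mu\le C_*\omega\Psi+C$, with $C_*$ independent of $M$. On the other hand, by \eqref{b2} and \eqref{evol},
\[
\pa_t\mu\ge\pa_t\Psi+C_1\ge\tfrac14M\omega\Psi-C+C_1 .
\]
For $M=4C_*$ and $C_1$ large, this is a contradiction. Hence $|\mu_j|\le(2C_0\,200^M+1)\e$, which is less than $\eta$ for small $\e$.

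\subsubsection*{Bounds of $\omega/\omega^*$, $R/R^*$, $|y|$ and $q$}
Let $f$ be $\log\omega$ or $\log R$. Follow a fixed label while both it and the opposite point are active. By \eqref{logR}, \eqref{abound}, \eqref{b} and \eqref{evol},
\[
\frac{\mathrm d}{\mathrm dt}(f-f^*)=\pa_tf-(\pa_tf)^*-(a-a^*)\pa_\xi f^*=O_*(\eta\omega)+O(1).
\]
With \eqref{margin} and \eqref{intomega} we get $|f-f^*|\le\e+C_*\eta+o(1)<\sqrt\eta$.

Next, \eqref{abound} and \eqref{intomega} give
\begin{equation}\label{ylow}
|y(s,t)|\ge|y(s,t_s)|/C_* .
\end{equation}
By \eqref{margin}, $|y|\ge w/C_*>\e w$. Finally, Lemma \ref{lem:ray} and \eqref{margin} give $|(s\pa_s)^jq|\le\e+o(1)<1$.

\subsubsection*{Bounds of $R$ and $P$}
Integrating $\pa_tR=-bR$ with the help of \eqref{b2}, we find
\begin{equation}\label{RP}
0.9P-o(1)\le R-R(s,t_s)\le1.1P+o(1),\qquad 0.9\int_{t_s}^t\frac\Omega R\dd t'\le\log\frac R{R(s,t_s)}+o(1).
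\end{equation}
Since $P\le60$ and $1-\e\le R(s,t_s)\le12+\e$, this gives $0.9\le R\le80$.

By \eqref{vars}, $s\pa_s\log\Omega=-1+\e k(1+\mu_1)/(\gamma R)$, and $5\le\e k(1+\mu_1)/\gamma\le7$. The entry time $t_s$ is nonincreasing in $|s|$. If $t_s>0$, then $|s|=2\ell(t_s)$, so $\Omega(s,t_s)\lesssim1$ and $s\pa_st_s=-k/(2A(t_s))$. To bound this last quantity, note that the label $s_0$ is always active. By \eqref{ylow}, $|y(s_0,t)|\gtrsim s_0^{k/12}$. So \eqref{vars} and \eqref{A} give
\begin{equation}\label{Alow}
\Omega(s_0,t)\sim\omega(s_0,t)\gtrsim s_0^{\e k/12-\gamma}\ge s_0^{-1/2},\qquad A\gtrsim s_0^{-1/2}.
\end{equation}
Hence $0\le-\Omega(s,t_s)\,s\pa_st_s\le1$, and differentiating $P$ yields
\begin{equation}\label{Pode}
-P+5\int_{t_s}^t\frac\Omega R\dd t'\ \le\ s\pa_sP\ \le\ -P+7\int_{t_s}^t\frac\Omega R\dd t'+1 .
\end{equation}
By \eqref{RP}, the right side is at most $-P+40$. Since $P=0$ at $|s|=2\ell(t)$, we conclude that $P\le40$.

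\subsubsection*{The hypotheses (H1) and (H2)}
From $P(s_0,t_1)\le40$ and \eqref{Alow} we get $t_1\lesssim s_0^{1/2}$ and $\dot d<0$. The last quantity in (H1) is $o(1)$, by \eqref{outer}.

A label that is in the core at time $t$ was in the core at all earlier times. For $1\le j\le3$ the weight $L^{k-j}d^{-2}=L^{k-j}\varsigma^{1-k}$ is nondecreasing in time. Integrating Lemma \ref{lem:core} in time, we therefore obtain (H2) with $o(1)$ in place of $\delta$. This completes the proof of Proposition \ref{prop:boot}. \hfill$\Box$

\section{Proof of Theorem \ref{teo}}\label{sec7}

Fix $\e$, $\delta$ and $s_0$ as in Proposition \ref{prop:boot}. For $|c^0|\le\delta$, let $T(c^0)$ be the supremum of the times $t_1$ such that the solution with datum \eqref{data} is smooth and satisfies (H1)--(H4) on $[0,t_1]$. Then $0\le T(c^0)\lesssim s_0^{1/2}$.

\subsubsection*{The choice of the initial curve}
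Suppose that, for every $c^0$, the function $d$ stays bounded away from zero up to the time $T(c^0)$. By Lemma \ref{lem:geo}, (H1) and \eqref{outer}, the quantity $\|X\|_{C^3}+|X|_*^{-1}$ stays bounded. So the solution continues smoothly past $T(c^0)$. By Proposition \ref{prop:boot}, (H1)--(H3) hold with strict inequalities, and with $\dot d<0$, on a slightly longer interval. They also hold there for all nearby parameters. Therefore $|c(T(c^0))|=\delta$.

Since $\dot\varsigma/\varsigma=-2A/(k-1)$, Lemma \ref{lem:core} at $s=0$ gives
\[
\dot c_j=\frac{2(k-j)}{k-1}A\,c_j+O(1).
\]
At any time $t\le T(c^0)$ with $|c(t)|=\delta$, it follows that
\[
\frac{\mathrm d}{\mathrm dt}|c|^2\ge\frac{4A\delta^2}{k-1}-C\delta>0,
\]
provided $s_0$ is small. Thus $T(c^0)$ is the first time at which $c$ meets the sphere $|c|=\delta$, and the crossing is transversal. Hence $T(c^0)$ is continuous in $c^0$, and it vanishes when $|c^0|=\delta$. The map $c^0\mapsto c(T(c^0))$ is then a continuous retraction of the closed ball onto its boundary. This contradicts Brouwer's theorem.

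So there is a parameter $c^0$ for which (H1)--(H4) hold on $[0,T)$, with $0<T=T(c^0)<\infty$, and
\[
|X(0,t)-X(\pi,t)|=2d(t)\longrightarrow0\qquad\text{as }t\to T .
\]
In particular, $T$ is the lifespan of this solution.

\subsubsection*{The limit curve}
The velocity is bounded by \eqref{outer}, so $X(\cdot,t)$ converges uniformly to some $X_T$, and $X_T(0)=X_T(\pi)$. By Proposition \ref{prop:high} and Lemma \ref{lem:geo}(a),
\[
|\pa_s^jX|\le C_jL^{k/100-j-1}\qquad(j\ge1).
\]
Since $k/100\ge N+2$ for small $\e$, the solution is bounded in $C^{N+1}$. This proves (i). It also shows that $X_T$ is smooth away from $0$ and $\pi$. The bounds $\rho\gtrsim L^{2k}$, Lemma \ref{lem:geo}(c) and (H1) pass to the limit, and so does the bound $x\gtrsim|s|^k$ on the rays. This proves (ii).

\subsubsection*{The shape of the neck}
We claim that $P(s,T):=\lim_{t\to T}P(s,t)\ge3$ for $0<|s|\le s_0/2$. Suppose instead that $P(\bar s,T)<3$, say with $0<\bar s\le s_0/2$. For $s\le\bar s$ we have $R(s,t_s)\le1+\e$. If $P(s,t)\le3$, then \eqref{RP} gives $R\le4.5$ up to time $t$, and \eqref{Pode} gives $s\pa_sP\ge P/9$. Integrating from $\bar s$ towards the origin, we get
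\[
P(s,t)\le3(s/\bar s)^{1/9}\qquad\text{for }2\ell(t)\le s\le\bar s,\quad t<T .
\]
By \eqref{A} and the bound for $\omega/\omega^*$,
\[
\log\frac{d(0)}{d(t)}=\int_0^tA\dd t'\lesssim1+\int_{2\ell(t)}^{1/4}P(s,t)\frac{\mathrm ds}s .
\]
The right side stays bounded as $t\to T$, which contradicts $d\to0$. This proves the claim.

By \eqref{RP}, $R(s,T)\ge\frac72$ for $0<|s|\le s_0/2$. Since $s\pa_s\log|y|=k/R$, at time $T$ we have $|s|^k\le\mathrm{const}\cdot|y|^{7/2}$ near $s=0$. By Lemma \ref{lem:geo}(b), the right half of the limit curve is locally a graph $x=H(y)$, and for $y\ne0$,
\[
0<H(y)\le\mathrm{const}\cdot|y|^{5/2},\qquad |yH'(y)|+|y^2H''(y)|\lesssim H(y).
\]
Hence $H$ is $C^2$ across $y=0$. The left half is the mirror image $x=-H(y)$. This proves (iii), and with it Theorem \ref{teo}. \hfill$\Box$

\end{document}
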